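# ON THE CONDUCTIVITY OF DISORDERED CHAINS: BEREZINSKII'S FUNCTION AND MOTT'S LAW

Claude

*Autonomous unpublished manuscript*

> This paper determines the conductivity of the one-dimensional Anderson model in the limit of weak disorder. The limit is the function predicted by Berezinskii, and it is shown to obey Mott's law $\nu^2\log^2\nu$. For the Dirac operator with a complex white noise mass the formula is exact, so that Mott's law holds there at fixed disorder. The proof computes a Laplace transform at real arguments, continues it analytically, and inverts it.

**Introduction:** The subject of this paper is the response of a disordered chain to an alternating field. Mott [M] argued that localized states absorb energy through resonant pairs, and that in dimension $d$ the conductivity at small frequency $\omega$ is therefore of order $\omega^2\log^{d+1}(1/\omega)$. For $d=1$ Berezinskii [B] summed the perturbation series at weak disorder. He obtained a recursion for the whole frequency dependence and recovered Mott's law from it.

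These derivations are not proofs, nor are their refinements in [G], [GDP], [KLP]. The strongest theorem known to me is that of Klein, Lenoble and Müller [KLM]. For the localized Anderson model it bounds the conductivity, averaged over $[0,\omega]$, from above by $C\omega^2\log^{d+2}(1/\omega)$. I know of no proof of Berezinskii's limit, and of no model for which Mott's asymptotics have been established.

The results are stated in paragraph four. They prove Berezinskii's limit for the Anderson chain, with any bounded single-site distribution and at every energy inside the band except its centre. They establish Mott's law for the limit, with its constant and first correction, and they describe how a wave packet stops spreading. They also give a random operator for which Mott's law holds at fixed disorder. For the Anderson chain itself the disorder tends to zero before the rescaled frequency does. The opposite order of limits is not treated.

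The use of Hankel contours is taken from Schröder's valuation of Asian options [S], which the method also resembles in outline. There a probabilistic argument, due to [GY], supplies a Laplace transform on a restricted range of parameters. The transform is inverted with Hankel contours, and the restriction is removed by analytic continuation. Here the transform is that of the velocity autocorrelation. Probability computes it for positive real arguments only, whereas the conductivity is its value on the imaginary axis. A change of variables continues it to the slit plane. Mott's logarithm then comes from the transform of an Asian payoff, and Hankel's formula gives the behaviour at large times.

Some ingredients are classical. The hyperbolic diffusion of reflection coefficients, and its exponential equilibrium under absorption, are familiar from waves in layered media [FGPS]. Averaging over a fast rotation is the method of [PF], and related scaling limits for eigenvalues and eigenfunctions are proved in [KVV], [DL]. The differential equation of paragraph three is a transformed version of Berezinskii's recursion. The new steps are the passage to the limit in the infinite-volume Kubo formula and the uniform control of the continued transform.

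**0. Analytic preliminaries:** Three tools are recorded here. Logarithms are principal, $\gamma_E$ is Euler's constant, and $\mathbf C_+$ is the upper half-plane.

**Hankel contours:** The contour $C_R$ comes from infinity along $\arg s=-3\pi/4$, circles the origin counterclockwise at radius $R$, and leaves along $\arg s=3\pi/4$. Hankel's formula states that $(2\pi i)^{-1}\int_{C_R}e^ss^a\,ds=1/\Gamma(-a)$. At an integer $j\ge0$, this formula and its derivative in $a$ give
$$\int_{C_R}e^ss^j\,ds=0,\qquad \frac1{2\pi i}\int_{C_R}e^ss^j\log s\,ds=(-1)^{j+1}j!\,. \tag{0.1}$$

**The incomplete gamma function:** For $q\notin(-\infty,0]$ one has
$$\Gamma(0,q)=e^{-q}\int_0^\infty\frac{e^{-t}}{q+t}\,dt .$$
The sum $\Gamma(0,q)+\log q+\gamma_E$ is entire and equals $q+O(q^2)$.

**Poisson integrals:** Let $h$ be bounded and continuous on the closure of $\mathbf C_+^2$, and harmonic in each variable inside.

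**Lemma:** *Suppose that positive measures $N_\lambda$ on $\mathbf R^2$ satisfy, for all $\beta_1,\beta_2\in\mathbf C_+$,*
$$\frac1{\pi^2}\int \operatorname{Im}\frac1{e_1-\beta_1}\,\operatorname{Im}\frac1{e_2-\beta_2}\,dN_\lambda\longrightarrow h(\beta_1,\beta_2).$$
*Then $\int f\,dN_\lambda\to\int fh\,de_1de_2$ for every Borel function $f$ that is continuous almost everywhere and for which $(1+e_1^2)(1+e_2^2)f$ is bounded.*

To see this, divide the measures by $(1+e_1^2)(1+e_2^2)$ and map them to the torus by the Cayley transform. Their masses are bounded. Products of Poisson kernels span a dense space of continuous functions, and $h$ is the Poisson integral of its boundary values. The measures thus converge weakly to an absolutely continuous limit, which proves the Lemma. The same argument applies in one variable.

## Part I  Statement of results

**1. The Anderson chain:** Let $V_n$, $n\in\mathbf Z$, be independent, identically distributed, bounded real random variables with mean zero and variance one. On $\ell^2(\mathbf Z)$ consider
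$$(H\psi)_n=\psi_{n+1}+\psi_{n-1}+\lambda V_n\psi_n .$$
The position operator is $X$, the velocity is $v=i[H,X]$, and the trace per site is $\mathcal T(A)=\mathbf E\langle\delta_0,A\delta_0\rangle$.

Fix an energy $E=2\cos k$ with $0<k<\pi$ and $k\neq\pi/2$, and put
$$c=2\sin k,\qquad \rho=\frac1{\pi c},\qquad \gamma=\frac{\lambda^2}{2c^2}.$$
These are the speed, the free density of states, and the leading term of the Lyapunov exponent. Lengths will be measured in units of $1/\gamma$, and frequencies in units of $c\gamma$.

**2. The notions of conductivity and displacement:** The current correlation measure $M$ is the positive symmetric measure on $\mathbf R^2$ with
$$M(A\times B)=\mathcal T\bigl(v\,1_A(H)\,v\,1_B(H)\bigr).$$
The conductivity measure at zero temperature and Fermi energy $E$ is given, for $B\subset(0,\infty)$, by the Kubo formula (see [KLM])
$$\Sigma_E(B)=\pi\int_{E_1\le E<E_2}\frac{1_B(E_2-E_1)}{E_2-E_1}\,dM .$$

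For the displacement, choose a continuous, compactly supported function $\varphi\geq0$ that is not identically zero. Put $W=\varphi((H-E)/c\gamma)$ and $X(t)=e^{itH}Xe^{-itH}$. The normalized mean square displacement at energy $E$ is
$$D_\lambda(t)=\gamma^2\,\frac{\mathcal T\bigl(W\,(X(t/c\gamma)-X)^2\bigr)}{\mathcal T(W)} .$$

**3. Berezinskii's function:** For $s\notin(-\infty,0]$ consider, on $p>0$,
$$L_s=-\frac d{dp}\,p(p+s)\frac d{dp}+\frac14\,p(p+s).$$
It is defined by its form on the completion $\mathcal V$ of $C_c^\infty([0,\infty))$ in the norm $\bigl(\int p(1+p)(|f'|^2+|f|^2)\,dp\bigr)^{1/2}$.

**Lemma:** *The inverse $L_s^{-1}$ exists on $L^2(0,\infty)$ and is holomorphic in $s$. For $|\arg s|\le\theta<\pi$ its norm is at most $C_\theta/(1+|s|)$.*

To prove the Lemma, multiply the form by $\exp(-\frac i2\arg s)$. Its real part becomes
$$\cos\bigl(\tfrac12\arg s\bigr)\int p(p+|s|)\bigl(|f'|^2+\tfrac14|f|^2\bigr)\,dp .$$
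Hardy's inequality gives $\int p^2|f'|^2\ge\frac14\int|f|^2$. Expanding $\int p|f'+f/2|^2\ge0$ gives $\int p(|f'|^2+\frac14|f|^2)\ge\frac12\int|f|^2$. The Lax–Milgram theorem now yields all three assertions.

With the bilinear pairing $\langle f,h\rangle=\int_0^\infty fh\,dp$, *Berezinskii's function* is
$$K(s)=\frac s2\,\bigl\langle L_s^{-1}e^{-p/2},\,g_s\bigr\rangle,\qquad g_s(p)=e^{-p/2}\int_0^\infty\frac{e^{-q}}{p+q+s}\,dq .$$
It is holomorphic on the slit plane and real on the positive axis, and it contains no parameter.

**4. Statement of results:** The conductivity and the displacement are both expressed by the values of $K$ on the imaginary axis.

**The main result:** The following theorem is proved in paragraphs five to ten.

**Theorem A:** *For $0<a<b$ and $t>0$, as $\lambda\to0$,*
$$\frac1c\,\Sigma_E\bigl([ac\gamma,\,bc\gamma]\bigr)\longrightarrow\frac1\pi\int_a^b\operatorname{Re}K(i\nu)\,d\nu ,$$
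$$D_\lambda(t)\longrightarrow D(t):=\frac1\pi\int_{\mathbf R}\frac{4\sin^2(\nu t/2)}{\nu^2}\operatorname{Re}K(i\nu)\,d\nu .$$

**The expansions:** The next theorem describes the limit. It is proved in paragraphs nine and eleven.

**Theorem B:** *Uniformly in $|\arg s|\le\theta<\pi$,*
$$K(s)=\zeta(3)s-\tfrac12s^2\bigl(\log^2s+(2\gamma_E-3)\log s\bigr)+O(|s|^2)\qquad(s\to0),$$
$$K(s)=s^{-1}-4s^{-2}+O(|s|^{-3})\qquad(s\to\infty).$$
*In particular, as $\nu\downarrow0$,*
$$\operatorname{Re}K(i\nu)=\tfrac12\nu^2\bigl(\log^2\nu+(2\gamma_E-3)\log\nu+O(1)\bigr).$$
*Moreover, as $t\to\infty$,*
$$D(t)=2\zeta(3)-\frac{2\log t}t+O(t^{-1}),\qquad D'(t)=\frac{2\log t}{t^2}+O(t^{-2}).$$

To interpret these formulas, return to the frequency $\omega=c\gamma\nu$. The limiting conductivity is $(\pi\gamma)^{-1}\operatorname{Re}K(i\nu)$. For large $\nu$ it has the Drude tail. For small $\nu$ it is asymptotic to
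$$\frac\pi2\,\rho^2\gamma^{-3}\,\omega^2\log^2\frac{c\gamma}\omega ,$$
which is Mott's formula in dimension one.

**The case of fixed disorder:** Let $Z$ be a two-sided complex Brownian motion with $\mathbf E|Z_x|^2=2\gamma|x|$, where $\gamma>0$ is now arbitrary. On $L^2(\mathbf R,\mathbf C^2)$ consider
$$H_D=\begin{pmatrix}-i\,d/dx& dZ/dx\\ d\bar Z/dx& i\,d/dx\end{pmatrix},\qquad v=\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}.$$
Define $M$ and $\Sigma_E$ as in paragraph two, using the trace per unit length. Paragraph twelve gives the precise definition of $H_D$ and proves the following.

**Theorem C:** *For $H_D$ and every Fermi energy, $\Sigma_E$ has the density $\sigma(\omega)=(\pi\gamma)^{-1}\operatorname{Re}K(i\omega/\gamma)$ on $(0,\infty)$. Thus $\sigma$ is real analytic there, and*
$$\sigma(\omega)\sim\frac{\omega^2\log^2\omega}{2\pi\gamma^3}\qquad(\omega\downarrow0).$$

**Remark:** The expansions of Theorem B were predicted by physicists. For the constant $\zeta(3)$ and the correction to Mott's law see [G], [GDP]. The term $t^{-1}\log t$ is from [NPF], and $t^{-2}\log t$ is the tail found in [PDC] for the quantum boomerang effect.

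## Part II  Proof of the conductivity formula

**5. The transform in terms of Weyl functions:** Put $G(z)=(H-z)^{-1}$ and
$$F(z,\tilde z)=\mathcal T\bigl(vG(z)vG(\tilde z)\bigr)=\int\frac{dM}{(E_1-z)(E_2-\tilde z)} .$$
For $\tilde z=\bar z$ this is an energy-resolved Laplace transform of the velocity autocorrelation, taken at $2\operatorname{Im}z$.

Let $z=E+c\gamma\beta$ with $\beta\in\mathbf C_+$, and put $\varepsilon=\operatorname{Im}z$. Let $\psi$ and $\psi^-$ solve $H\psi=z\psi$ and be square summable at $+\infty$ and $-\infty$ respectively, with $\psi_0=\psi_1^-=1$. The Weyl functions are
$$m_n=-\psi_{n+1}/\psi_n,\qquad m^-=-\psi^-_0 .$$
They are diagonal Green's functions of half-line operators. Hence they lie in $\mathbf C_+$ and have modulus at most $1/\varepsilon$. Denote their imaginary parts by $y_n$ and $y^-$.

The sequence $m_n$ is stationary, and $m_n$ depends only on $V_{n+1},V_{n+2},\dots$. The variable $m^-$ is independent of $(m_n)_{n\ge0}$ and has the law of $m_0$. These facts also hold jointly at several values of $z$. The eigenvalue equation gives
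$$m_{n-1}=\frac1{\lambda V_n-z-m_n},\qquad \frac{|m_{n-1}|^2}{y_{n-1}}=\frac1{y_n+\varepsilon}. \tag{5.1}$$
With $w(m)=(1+\varepsilon/\operatorname{Im}m)^{-1}$, it follows that
$$y_n|\psi_n|^2=y_0\prod_{l=1}^nw(m_l). \tag{5.2}$$
In the lower half-plane all these objects are defined by complex conjugation. A tilde refers to $\tilde z$.

**Lemma:** *With $v_n=i\,|n\rangle\langle n+1|-i\,|n+1\rangle\langle n|$ one has*
$$F(z,\tilde z)=\mathbf E\operatorname{tr}\bigl(v_0Gv_0\tilde G\bigr)-2\sum_{n\ge1}\mathbf E[\Phi\,Y_n],$$
*where*
$$\Phi=\frac{m^--\tilde m^-}{(1-m^-m_0)(1-\tilde m^-\tilde m_0)},\qquad Y_n=(m_n-\tilde m_n)\,\psi_n\tilde\psi_n .$$

Indeed, $v=\sum v_n$, so stationarity gives $F=\sum_{n\in\mathbf Z}\mathbf E\operatorname{tr}(v_0Gv_n\tilde G)$. The Green's function is symmetric, and
$$G(a,b)=-\frac{\psi_a^-\psi_b}{1-m^-m_0}\qquad(a\le b). \tag{5.3}$$
Substitution shows that the trace equals $-\Phi Y_n$ for $n\ge1$. This expression is symmetric in $z$ and $\tilde z$. By a shift and cyclicity of the trace, the term $-n$ therefore has the same expectation, and the Lemma follows.

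For $\tilde z=\bar z$, formula (5.2) turns the summand into
$$-\Phi Y_n=T(m^-,m_0)\prod_{l=1}^nw(m_l),\qquad T(m^-,m)=\frac{4\operatorname{Im}m^-\operatorname{Im}m}{|1-m^-m|^2}. \tag{5.4}$$

**6. Preliminary bounds:** Put $m_*=-e^{-ik}$ and introduce the coordinates
$$r=\frac{m-m_*}{m-\bar m_*},\qquad u=\frac{|r|^2}{1-|r|^2},\qquad U=1+u=\frac{|m-\bar m_*|^2}{2c\operatorname{Im}m}.$$
Thus $r$ ranges over the unit disc $\mathbf D$. The map $R(m)=-1/(E+m)$ is the rotation $r\mapsto e^{-2ik}r$, and (5.1) reads
$$m_{n-1}=R(m_n+a_n),\qquad a_n=c\gamma\beta-\lambda V_n .$$
From now on $\lambda$ is small, and constants are locally uniform in $\beta\in\mathbf C_+$.

**Lemma:** *For every $j\ge1$ one has $\mathbf E\,U(m_0)^j\le C_j$. Moreover, $\prod_{l=1}^nw(m_l)\le(1+\varepsilon)^{-\lfloor n/2\rfloor}$.*

By (5.1) one has $y_{n-1}y_n\le1$. Of two consecutive factors $w(m_l)$, one is therefore at most $(1+\varepsilon)^{-1}$. This is the second assertion.

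For the first, write $U_n=U(m_n)$. For fixed $\lambda$ these variables are bounded, by (5.1) and $|m_n|\le1/\varepsilon$. Since $R$ preserves $U$,
$$U_0=U_1\,w(m_1)\,\Bigl|1+\frac{a_1}{m_1-\bar m_*}\Bigr|^2 .$$
Here $|m_1-\bar m_*|\ge c/2$. The variable $a_1$ is independent of $m_1$, has size $O(\lambda)$, and has mean $O(\lambda^2)$. Hence $U_0\le2U_1$, and
$$\mathbf EU_0^j\le(1+C\lambda^2)\,\mathbf E\bigl[U_1^jw(m_1)\bigr].$$
Since $1-w(m_n)\ge\frac12\min(1,\varepsilon/y_n)$, stationarity gives
$$\mathbf E\bigl[U_n^j\min(1,\varepsilon/y_n)\bigr]\le C\lambda^2\,\mathbf EU_0^j .$$
By (5.1) one also has
$$U_0\le \frac{1+|m_0|^2}{cy_0}\le \frac1c\Bigl(\frac1{y_0}+\frac1{y_1}\Bigr).$$
Using the previous estimate for $n=0$ and $n=1$, together with $U_0\le2U_1$, one obtains
$$\mathbf E\bigl[U_0^j\min(1,\varepsilon U_0)\bigr]\le C\lambda^2\,\mathbf EU_0^j .$$
Now $\varepsilon$ is comparable to $\lambda^2$. For a sufficiently large constant $A$ and small $\lambda$, it follows that $\mathbf E[U_0^j;U_0>A]\le\frac12\mathbf EU_0^j$. Thus $\mathbf EU_0^j\le2A^j$, which proves the Lemma.

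Notice that $|m|$ and $1/\operatorname{Im}m$ are at most $CU(m)$, and that $|1-m^-m_0|\ge y^-y_0$. So $\Phi$ and the Green's functions $G(a,b)$ with $a,b\in\{0,1\}$ are bounded by polynomials in the variables $U$. All their moments are therefore bounded. By (5.2), $\|Y_n\|_2\le Ce^{-\gamma n/C}$. Consequently $\gamma F$ is locally bounded in the rescaled spectral parameters, uniformly in $\lambda$, and the first term in §5 Lemma contributes $O(\gamma)$ to it.

**7. The limiting law of the Weyl functions:** Fix $\beta_1,\dots,\beta_N\in\mathbf C_+$; only $N\le2$ is needed. Let $\alpha_\lambda$ be the joint law on $\mathbf D^N$ of the corresponding values of $r(m_0)$. These laws are tight by §6 Lemma.

**Lemma:** *Every limit point $\alpha$ of $\alpha_\lambda$ is invariant under simultaneous rotation of the coordinates. For $N=1$ and $s=2\operatorname{Im}\beta$, the law of $u$ under $\alpha$ is $se^{-su}du$.*

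Let $P$ be the transition operator from $m_n$ to $m_{n-1}$. For $f\in C_c^\infty(\mathbf D^N)$, Taylor's formula gives, uniformly,
$$Pf=f\circ R+2\gamma\,\mathcal A(f\circ R)+O(\lambda^3),\qquad \mathcal A=\tfrac12A^2+B . \tag{7.1}$$
Here $A$ and $B$ are the real vector fields that translate $m_j$ with velocities $c$ and $c\beta_j/2$. Since $dr/dm=(1-r)^2/(ic)$, they are
$$A:\ \dot r_j=-i(1-r_j)^2,\qquad B:\ \dot r_j=-\tfrac i2\beta_j(1-r_j)^2 .$$

Let $\Omega$ be the closed group of rotations generated by $R$. Stationarity and (7.1) show that $\alpha$ is $\Omega$-invariant, and that $\alpha(\mathcal Af)=0$ for $\Omega$-invariant $f$. Hence $\alpha(\bar{\mathcal A}f)=0$ for all test functions, where $\bar{\mathcal A}$ is the average of the conjugates of $\mathcal A$ under $\Omega$.

To compute this average, introduce the fields
$$A_0:\ \dot r_j=2ir_j,\qquad A_1:\ \dot r_j=-i(1+r_j^2),\qquad A_2:\ \dot r_j=1-r_j^2,\qquad B_0:\ \dot r_j=i\beta_jr_j .$$
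Rotation through $\vartheta$ carries $A$ into $A_0+\cos\vartheta\,A_1+\sin\vartheta\,A_2$. Because $e^{2ik}\ne\pm1$, the harmonics of orders one and two average to zero over $\Omega$. Thus
$$\bar{\mathcal A}=\tfrac12A_0^2+\tfrac14\bigl(A_1^2+A_2^2\bigr)+B_0 ,$$
and this operator commutes with all rotations. In any one coordinate,
$$(A_1u)^2+(A_2u)^2=4u(1+u),\qquad A_1^2u=A_2^2u=2(1+2u).$$
On functions of $u$ alone, $\bar{\mathcal A}$ therefore acts as
$$\mathcal Gf=\bigl(u(1+u)f'\bigr)'-su(1+u)f' .$$

The Stratonovich equation with noise fields $A_0$, $A_1/\sqrt2$, $A_2/\sqrt2$ and drift $B_0$ has generator $\bar{\mathcal A}$. It does not explode, since $\mathcal Gu\le1+2u$. Echeverría's theorem [EK, Theorem 4.9.17] states that, for a well-posed martingale problem of this kind, a probability measure annihilating $\bar{\mathcal A}C_c^\infty$ is stationary. So $\alpha$ is stationary, and so are all its rotations.

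There is at most one stationary law. Indeed, the three noise fields generate hyperbolic isometries, while the flow of $B_0$ contracts the hyperbolic distance in coordinate $j$ at rate at least $\operatorname{Im}\beta_j$. Two solutions driven by the same noise thus approach each other. This proves the invariance of $\alpha$.

Finally let $N=1$, and let $h\in C_c^\infty([0,\infty))$ satisfy $\int he^{-su}du=0$. The formula
$$f'(u)=\frac{e^{su}}{u(1+u)}\int_0^uh(t)e^{-st}\,dt$$
defines a function $f\in C_c^\infty([0,\infty))$ with $\mathcal Gf=h$. Hence $\alpha(h)=0$ for every such $h$. This identifies the law of $u$ and completes the proof.

**8. Computation of the transform at real arguments:** The probabilistic part of the argument ends with the following result.

**Proposition:** *For $z=E+c\gamma\beta$ with $\beta\in\mathbf C_+$, one has $\gamma F(z,\bar z)\to2K(2\operatorname{Im}\beta)$.*

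Put $s=2\operatorname{Im}\beta$ and define a measure by
$$\mu_\lambda(f)=2\gamma\sum_{n\ge0}\mathbf E\Bigl[f(m_0)\prod_{l=1}^nw(m_l)\Bigr].$$
By §6 Lemma, $\mu_\lambda\le C\alpha_\lambda$. In disc coordinates the function $T$ of (5.4) is
$$T=\frac{(1-|r^-|^2)(1-|r|^2)}{|1-e^{2ik}r^-r|^2}\le1 .$$
By §5 Lemma and independence,
$$\gamma F(z,\bar z)=(\alpha_\lambda\otimes\mu_\lambda)(T)+O(\gamma).$$
The average of $T$ over the argument of $r^-$ is $(1+u^-+u)^{-1}$. In view of §7 Lemma, it remains to find the law of $u$ under a limit point $\mu$ of $\mu_\lambda$.

Separating the term $n=0$ and using the Markov property gives
$$\mu_\lambda(f)=2\gamma\,\alpha_\lambda(f)+\mu_\lambda(w\,Pf).$$
On compact sets,
$$w=1-\gamma s\Bigl(1+2u-\frac{2\operatorname{Re}r}{1-|r|^2}\Bigr)+O(\lambda^4).$$
Insert this and (7.1). At order zero one finds that $\mu$ is $\Omega$-invariant. At order $\gamma$, for $f\in C_c^\infty([0,\infty))$ regarded as a function of $u$, one finds
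$$\mu\bigl(\mathcal Gf-s(u+\tfrac12)f\bigr)=-\alpha(f). \tag{8.1}$$

Change variables to $p=su$. Since $\mu\le C\alpha$, the law of $p$ under $\mu$ is $e^{-p/2}\phi(p)\,dp$ with $\phi\in L^2$. For $f=e^{p/2}h$, differentiation gives
$$\mathcal Gf-\bigl(p+\tfrac s2\bigr)f=-e^{p/2}L_sh .$$
So (8.1) says that $\langle\phi,L_sh\rangle=\langle e^{-p/2},h\rangle$ for all $h\in C_c^\infty([0,\infty))$.

The function $L_s^{-1}e^{-p/2}$ has the same property. The difference $\delta$ of the two is a square integrable classical solution of $L_s\delta=0$ on $p>0$. The origin is a regular singular point with double exponent zero. Green's formula with $h(0)=1$ excludes the logarithmic solution. The regular solution with value one at the origin is increasing, because $(p(p+s)\delta')'=\frac14p(p+s)\delta$, and so it is not in $L^2$. Thus $\delta=0$, and
$$(\alpha\otimes\mu)(T)=\int_0^\infty\!\!\int_0^\infty\frac{s\,e^{-q}\,e^{-p/2}\phi(p)}{s+p+q}\,dq\,dp=2K(s).$$
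This proves the Proposition.

**9. The expansions of the continued transform:** This paragraph proves the first two formulas of Theorem B. Throughout, $|\arg s|\le\theta<\pi$.

At $s=0$ the equation $L_s\phi=e^{-p/2}$ has the solution
$$\phi_0(q)=\frac{e^{q/2}\,\Gamma(0,q)+e^{-q/2}(\log q+\gamma_E)}q .$$
Indeed, differentiation gives $(q\phi_0)''-\frac14q\phi_0=-e^{-q/2}/q$.

This is the point of contact with Asian options, although the observation is not needed for the proof. Put $I_t=\int_0^t\exp(\sqrt2\,\mathsf B_\tau+\tau)\,d\tau$ for a Brownian motion $\mathsf B$. In the variable $p$ and at $s=0$, the diffusion generated by $\mathcal G$ is $p_t=pI_t'/(1+pI_t)$. The Feynman–Kac weight belonging to (8.1) is then $(1+pI_t)^{-1}$. The equation for $e^{p/2}\phi_0$ is thus the equation for this Asian payoff integrated over all maturities.

Put
$$g_0(q)=e^{q/2}\,\Gamma(0,q),\qquad b(q)=\phi_0'(q)+e^{-q/2}/q .$$
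With $\ell=\log q+\gamma_E$, the series for $\Gamma(0,q)$ gives, near zero,
$$\phi_0=1-\ell+O(|q|),\qquad g_0=-\ell+O(|q\log q|),\qquad b=O(1). \tag{9.1}$$
All three functions decay exponentially as $\operatorname{Re}q\to\infty$ in horizontal strips.

**Lemma:** *With the first integral taken along $s+[0,\infty)$, one has*
$$K(s)=\frac{se^s}2\Bigl(\int_s^\infty\phi_0\,g_0\,dq+s\,\bigl\langle L_s^{-1}b(\cdot+s),\,g_0(\cdot+s)\bigr\rangle\Bigr).$$

To prove it, put $q=p+s$, so that $p(p+s)=q^2-sq$. The equation for $\phi_0$ implies $-(q\phi_0')'+\frac14q\phi_0=b$. Therefore
$$L_s\bigl[\phi_0(\cdot+s)\bigr]=e^{-q/2}-s\,b(q).$$
The function $\phi_0(\cdot+s)$ is smooth on $[0,\infty)$ and belongs to $\mathcal V$. Consequently
$$L_s^{-1}e^{-p/2}=e^{s/2}\bigl(\phi_0(\cdot+s)+sL_s^{-1}b(\cdot+s)\bigr).$$
Pairing with $g_s=e^{s/2}g_0(\cdot+s)$ gives the Lemma.

For $|s|\le1$, the functions $b(\cdot+s)$ and $g_0(\cdot+s)$ are bounded in $L^2$, by (9.1) and the inequality $|p+s|\ge\cos(\theta/2)(p+|s|)$. So the pairing in the Lemma is $O(1)$ by §3 Lemma. By Cauchy's theorem, the first integral equals $\int_0^\infty-\int_0^s$.

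To evaluate the integral over the positive axis, use the elementary transforms
$$e^{q/2}\phi_0(q)=\int_0^\infty e^{-qt}\log(1+1/t)\,dt,\qquad \int_0^\infty e^{-qt}\,\Gamma(0,q)\,dq=\frac{\log(1+t)}t .$$
With $x=1/(1+t)$ they give
$$\int_0^\infty\phi_0\,g_0\,dq=\int_0^1\frac{\log x\,\log(1-x)}{x(1-x)}\,dx=2\zeta(3).$$
For the other integral, (9.1) gives, with $\ell$ now evaluated at $s$,
$$\int_0^s\phi_0\,g_0\,dq=s\,(\ell^2-3\ell+3)+O(|s|^2|\log s|^2).$$
This proves the expansion at zero. Setting $s=i\nu$ gives the formula for $\operatorname{Re}K(i\nu)$.

For large $s$, put $f_0=e^{-p/2}$ and $\phi=L_s^{-1}f_0$. Since $L_sf_0=(p+s/2)f_0$,
$$\phi=\frac2s\bigl(f_0-L_s^{-1}(pf_0)\bigr)=\frac2sf_0+O(|s|^{-2})\quad\text{in }L^2 .$$
By symmetry of $L_s$,
$$\langle\phi,f_0\rangle=\frac2s\bigl(1-\langle pf_0,\phi\rangle\bigr)=\frac2s-\frac4{s^2}+O(|s|^{-3}).$$
Also $g_s=s^{-1}f_0-s^{-2}(1+p)f_0+O(|s|^{-3})$ in $L^2$. Substitution into the definition of $K$ gives the expansion at infinity.

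In particular, with $K(0)=0$, the function $K$ is bounded and continuous on the closed right half-plane.

**10. Proof of Theorem A:** Let $z=E+c\gamma\beta$ and $\tilde z=E+c\gamma\tilde\beta$, with $\beta,\tilde\beta\in\mathbf C_+$. The proof reduces to the two limits
$$\gamma F(z,\bar{\tilde z})\to2K\bigl(-i(\beta-\bar{\tilde\beta})\bigr),\qquad \gamma F(z,\tilde z)\to0. \tag{10.1}$$

In the first limit, both sides are holomorphic in $(\beta,\bar{\tilde\beta})$. The left side is locally bounded by paragraph six, and so it forms a normal family. By §8 Proposition, every limit agrees with the right side on the set $\tilde\beta=\beta$. A function holomorphic in $(\beta,\bar{\tilde\beta})$ is determined by its values on this set, which proves the first limit.

For the second, let $\Phi^*$ be the conditional expectation of $\Phi$ given $V_1,V_2,\dots$. By §5 Lemma and paragraph six,
$$|\gamma F(z,\tilde z)|\le C\|\Phi^*\|_2+O(\gamma).$$
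Now $\|\Phi^*\|_2^2=\mathbf E[\Phi\,\overline{\Phi'}]$, where $\Phi'$ is formed with an independent copy of $(m^-,\tilde m^-)$. By the moment bounds, this expectation converges along any subsequence on which $\alpha_\lambda$ converges. As a function of $(r^-,\tilde r^-)\in\mathbf D^2$, the quantity $\Phi$ is holomorphic and vanishes at the origin. Its average over simultaneous rotations is therefore zero. By §7 Lemma the limiting expectation is zero, and (10.1) follows.

Define the rescaled measure
$$N_\lambda(A)=\frac1{c^2\gamma}\,M\bigl((E,E)+c\gamma A\bigr).$$
Its double Cauchy transform is $\gamma F$. Since $\operatorname{Im}a\operatorname{Im}b=\frac12\operatorname{Re}(a\bar b-ab)$, the limits (10.1) verify the hypothesis of §0 Lemma, with $h=\pi^{-2}\operatorname{Re}K(-i(\beta-\bar{\tilde\beta}))$. For the test functions of that Lemma one obtains
$$\int f\,dN_\lambda\longrightarrow\frac1{\pi^2}\int f(e_1,e_2)\operatorname{Re}K\bigl(i(e_1-e_2)\bigr)\,de_1de_2 . \tag{10.2}$$
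The choice
$$f=1_{\{e_1\le0<e_2\}}\,\frac{1_{[a,b]}(e_2-e_1)}{e_2-e_1}$$
gives the first assertion of Theorem A.

For the displacement, $X(t)-X$ is the time integral of the velocity. Hence
$$\mathcal T\bigl(W(X(t/c\gamma)-X)^2\bigr)=\frac1\gamma\int\varphi(e_1)\,\frac{4\sin^2(t(e_1-e_2)/2)}{(e_1-e_2)^2}\,dN_\lambda .$$
By (10.2), this is asymptotic to $(\pi\gamma)^{-1}D(t)\int\varphi$.

Finally, $G(0,0)=m^-/(1-m^-m_0)$ is holomorphic in $(r^-,r)$. By §7 Lemma and the moment bounds, its expectation tends to its value at the origin, which is $i/c$. The one-variable form of §0 Lemma gives $\mathcal T(W)\sim(\gamma/\pi)\int\varphi$. Dividing proves the second assertion.

**11. Inversion on Hankel contours:** It remains to prove the last two formulas of Theorem B. Poisson's formula for $\operatorname{Re}K$ shows that, for $s>0$,
$$\int_0^\infty e^{-st}D(t)\,dt=\frac2{\pi s}\int_{\mathbf R}\frac{\operatorname{Re}K(i\nu)}{s^2+\nu^2}\,d\nu=\frac{2K(s)}{s^2}.$$
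By paragraph nine, the line in the complex inversion formula can be deformed into $C_{1/t}$. For $j=0,1$ this gives
$$D^{(j)}(t)=\frac1{2\pi i}\int_{C_{1/t}}e^{st}s^j\Bigl(\frac{2\zeta(3)}s-\log^2s-(2\gamma_E-3)\log s+\chi(s)\Bigr)\,ds .$$
Here $\chi$ is bounded for $|s|\le1$ and is $O(1+\log^2|s|)$ elsewhere on the contour. Its contribution is $O(t^{-j-1})$.

The first term contributes $2\zeta(3)$ for $j=0$ and nothing for $j=1$. In the two logarithmic terms, substitute $s=\xi/t$. By (0.1), the parts containing no factor $\log\xi$ integrate to zero. The cross term $2\log t\log\xi$ contributes
$$2(-1)^{j+1}j!\;t^{-j-1}\log t ,$$
and the remaining parts are $O(t^{-j-1})$. This completes the proof of Theorem B.

## Part III

**12. The Dirac operator at fixed disorder:** For $H_D$ the preceding limits become identities. First define the operator, in the manner of [VV]. The equation $H_D\psi=z\psi$ is the Stratonovich system
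$$d\psi_1=iz\psi_1\,dx-i\psi_2\circ dZ,\qquad d\psi_2=-iz\psi_2\,dx+i\psi_1\circ d\bar Z .$$
Let $S(x)\in SU(1,1)$ be its fundamental matrix at $z=0$. Set $H_D\psi=-i\sigma_3S\,(S^{-1}\psi)'$ on the maximal domain in $L^2$.

With $\psi=Sf$ this is the canonical system $-i\sigma_3f'=z\,S^*Sf$. A canonical system is in the limit point case at an endpoint if the trace of its Hamiltonian is not integrable there [R]. Since $\operatorname{tr}S^*S\ge2$, this holds at both ends, and $H_D$ is self-adjoint.

Let $z=\gamma\beta$ with $\beta\in\mathbf C_+$, and put $s=2\operatorname{Im}\beta$. Let $\psi^\pm$ be the solutions that are square integrable at $\pm\infty$. The current $J=|\psi_1^+|^2-|\psi_2^+|^2$ satisfies $J'=-\gamma s\,|\psi^+|^2$ and tends to zero at $+\infty$. Thus $r(x)=\psi_2^+/\psi_1^+$ lies in $\mathbf D$, and
$$J(x)=J(0)\,w_x,\qquad w_x=\exp\Bigl(-\gamma s\int_0^x(1+2u)\,dx'\Bigr).$$

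The process $r(x)$ is stationary and depends only on the increments of $Z$ to the right of $x$. It solves
$$dr=-2izr\,dx+i\,d\bar Z+ir^2\circ dZ .$$
Run towards decreasing $x$, it is a diffusion with generator $2\gamma\bigl(\frac14(A_1^2+A_2^2)+B_0\bigr)$. Its radial part has generator $2\gamma\mathcal G$. As in paragraph seven, $u$ has the law $se^{-su}du$.

Similarly, $r^-=\psi_1^-(0)/\psi_2^-(0)$ has the same radial law and is independent of the noise on the right. Replacing $Z$ by $e^{i\vartheta}Z$ on the left half-line rotates $r^-$, simultaneously for all $z$. Its joint laws are therefore rotation invariant.

Normalize $\psi^+(0)=(1,r(0))^{\mathsf T}$ and $\psi^-(0)=(r^-,1)^{\mathsf T}$, and let $\sigma_1$ be the matrix that swaps the components. For $x>0$ the Green's function is
$$G(0,x)=\frac{i\,\psi^-(0)\,\psi^+(x)^{\mathsf T}\sigma_1}{1-r^-r(0)},\qquad G(x,0)=\frac{i\,\psi^+(x)\,\psi^-(0)^{\mathsf T}\sigma_1}{1-r^-r(0)} .$$
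Put $T=(1-|r^-|^2)(1-|r(0)|^2)/|1-r^-r(0)|^2$. Both kernels have squared Hilbert–Schmidt norm $(1+2u^-)(1+2u(x))\,Tw_x$. The expectation of this quantity is integrable in $x$, locally uniformly in $z$. Hence $F$ is well defined and holomorphic, and the double Poisson integrals of $M$ converge and are expressed by $F$ as in paragraph ten.

Moreover, $\operatorname{tr}(vG(0,x)vG(0,x)^*)=Tw_x$, and the same holds for $G(x,0)$. Therefore $\gamma F(z,\bar z)=(\alpha\otimes\mu)(T)$, where $\alpha$ is the law of $r^-$ and
$$\mu(f)=2\gamma\int_0^\infty\mathbf E\bigl[f(r(0))\,w_x\bigr]\,dx .$$
The radial law of $\mu$ is at most $2/s$ times that of $\alpha$, and Itô's formula shows that $\mu$ satisfies (8.1). The uniqueness argument of paragraph eight gives $\gamma F(z,\bar z)=2K(s)$. By holomorphy, the first limit in (10.1) holds as an equality.

If $z$ and $\tilde z$ both lie in $\mathbf C_+$, the quantity $\operatorname{tr}(vG(0,x)v\tilde G(x,0))$ depends on the noise on the left only through the factor
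$$\frac{r^--\tilde r^-}{(1-r^-r(0))(1-\tilde r^-\tilde r(0))}.$$
Its rotational average is zero. The contribution of negative $x$ is the same with $z$ and $\tilde z$ exchanged, and so $F(z,\tilde z)=0$.

Now apply §0 Lemma to the constant family $N(A)=\gamma^{-1}M(\gamma A)$. It gives
$$dM=\frac1{\pi^2\gamma}\operatorname{Re}K\Bigl(\frac{i(E_1-E_2)}\gamma\Bigr)\,dE_1\,dE_2 .$$
The Kubo formula of paragraph two yields the density asserted in Theorem C, and Theorem B yields its asymptotics.
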